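\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\efrak}{\mathfrak{e}}
\newcommand{\ffrak}{\mathfrak{f}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\Acal}{\mathscr{A}}
\newcommand{\Bcal}{\mathscr{B}}
\newcommand{\Ccal}{\mathscr{C}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Xcal}{\mathscr{X}}
\DeclareMathOperator{\rk}{rank}
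\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{A Chabauty--Coleman bound at every prime, with an error term independent of the prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G35; Secondary 11G25, 14G05, 14G22}

\begin{abstract}
Coleman's bound for the rational points of a curve is the number of points modulo an auxiliary prime $p$ plus the error term $2g-2$. Caro and Pasten found an analogue for surfaces in abelian varieties of rank at most one. It requires a large prime and a condition on the special fibre, and its error term is about $p\cdot c_1^2$. We remove both requirements, and we replace the error term by a polynomial in the degree that does not involve $p$. When the abelian variety has geometrically simple reduction, we prove the same bound in every dimension and for every rank up to the codimension. For surfaces that satisfy the reduction condition of Caro and Pasten, the error term is $2c_1^2$ once $p$ exceeds a power of the degree.
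\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Chabauty--Coleman bound}
Consider a smooth projective curve $C$ of genus $g\ge2$ over $\Q$ whose Jacobian has rank less than $g$. Chabauty \cite{Chabauty} showed that $C(\Q_p)$ meets the $p$-adic closure of the Mordell--Weil group in a finite set. Coleman \cite{Coleman} estimated this set and obtained
\begin{equation}\label{EqnColeman}
\#C(\Q)\le\#C'(\F_p)+2g-2
\end{equation}
whenever $p>2g$ and $C$ has good reduction $C'$ at $p$. The error term $2g-2$ does not grow with $p$, and nothing but smoothness is asked of $C'$.

\subsection{Higher dimension}
Let $X$ be a smooth, geometrically irreducible subvariety of dimension $d\ge1$ in an abelian variety $A$ of dimension $n>d$ over $\Q_p$, with good reduction $X'\subseteq A'$. Let $\Gamma$ be the closure of a finitely generated group $G\le A(\Q_p)$. For $d=2$ and $\rk G\le1$, Caro and Pasten \cite{CP} proved
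\begin{equation}\label{EqnCP}
\#X(\Q_p)\cap\Gamma\le\#X'(\F_p)+\frac{p-1}{p-2}\left(p+4p^{1/2}+3\right)c_1^2(X)
\end{equation}
under two assumptions. First, $p$ must exceed an explicit expression in the intersection numbers of $X$. Second, either $A'$ is geometrically simple, or $n=3$, $X$ is of general type and $X'$ contains no elliptic curve.

Balakrishnan and Caro \cite{BC} refined the method for the surface $W_2$ of a hyperelliptic curve of genus $3$ with an odd degree model. There $p\ge11$ suffices, the condition on elliptic curves remains, and the error term is $2p+12p^{1/2}+7$. In higher rank and dimension one has Siksek's criterion \cite{Siksek} and Park's conditional bound \cite{Park} for symmetric powers of curves, as well as qualitative statements derived from Ax's theorem \cite{Hast}.

Thus \eqref{EqnCP} differs from \eqref{EqnColeman} by a factor $p$ in the error term, by the hypothesis on the special fibre, and by the restriction on the rank. We address these three points, and we also remove the lower bound on $p$.

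\subsection{Results}
Fix an ample divisor $H$ on $A$ and put $\deg_HX=H^d\cdot X$. Let $X^\circ$ be the complement in $X$ of all the translates of positive-dimensional abelian subvarieties that it contains over the algebraic closure. The next two statements follow from Theorem \ref{ThmMain}, which allows unramified extensions of $\Q_p$.

\begin{theorem}[Main result, case over $\Q_p$]\label{ThmA}
There is an effectively computable constant $c=c(n)$ with the following property. Let $p$ be any prime, let $X$, $A$, $G$, $\Gamma$ be as above, and put $\Delta=(2\deg_HX)^c$. Assume one of the following:
\begin{itemize}
\item[(i)] $X$ is a surface of general type and $\rk G\le1$.
\item[(ii)] $A'$ is geometrically simple and $\rk G\le n-d$.
\end{itemize}
Then
$$\#X^\circ(\Q_p)\cap\Gamma\le\#X'(\F_p)+\Delta.$$
\end{theorem}

We have $X^\circ=X$ in case (ii), and also whenever the hypotheses of \eqref{EqnCP} hold. The rank condition in (ii) is the whole range in which a dimension count predicts a finite intersection. For large primes we get the following counterpart of \eqref{EqnColeman}.

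\begin{theorem}\label{ThmB}
Let $d=2$ and $p>\Delta$. Assume either that {\rm(ii)} holds, or that {\rm(i)} holds, $n=3$ and $X'$ contains no elliptic curve. Then
$$\#X(\Q_p)\cap\Gamma\le\#X'(\F_p)+2c_1^2(X).$$
\end{theorem}

Without (i) or (ii) the error term can grow with $p$, and we determine the largest possible order of growth. Let $K/\Q_p$ be a finite extension with ramification index $\efrak$ and residue field $\kk$ of order $q$, and take $X$, $A$, $G$ over $K$. Let $V\subseteq\Lie A$ be the $K$-span of $\Log G$. Call a point of $X(K)\cap\Gamma$ \emph{isolated} if it is isolated in $\{P\in X(\C_p):\Log P\in V\otimes\C_p\}$. Let $\Mcal$ be an ample line bundle on the smooth model $\Xcal$ of $X$ such that $\Mcal\otimes K_\Xcal^{-1}$ is globally generated, and put
\begin{equation}\label{EqnB}
\delta=\Mcal^d\cdot X,\qquad \Bcal=\Bcal(d,\efrak,\delta)=\bigl(2^{d^2+11}\efrak^2\delta\bigr)^{2^d}.
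\end{equation}
For a surface of general type one can take $\Mcal=K_\Xcal$, so that $\delta=c_1^2(X)$.

\begin{theorem}\label{ThmC}
For every $K$ and $G$, each residue disk of $X$ contains at most $\Bcal$ isolated points. If $\efrak<p-1$, the total number of isolated points is at most
$$\#X'(\kk)+d\,\delta\,\Bcal\cdot(q+1)^{d-1}.$$
\end{theorem}

\begin{remark}
The example in Section \ref{SecExample} shows that the exponent $d-1$ is optimal. It also shows that Theorem \ref{ThmA} fails if rank $2$ is allowed in (i), or if simplicity is dropped in (ii).
\end{remark}

\begin{remark}
We do not know whether $\Delta$ can be replaced by a constant multiple of $K_X^d$ at all primes. For the primes below $\Delta$ at which \eqref{EqnCP} applies, that bound can be numerically smaller than ours. Over ramified extensions we prove only Theorem \ref{ThmC}.
\end{remark}

\begin{remark}
The uniform Mordell--Lang theorem \cite{GGK} bounds $\#X^\circ\cap G$. It does not apply to $\Gamma$, which has infinite rank as soon as $G$ is infinite.
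\end{remark}

\subsection{Sketch of the method: most tangent disks are empty}
Let $E\subseteq X'$ be the locus where the tangent space meets the reduction of $V$. A residue disk outside $E$ contains at most one point. The factor $p$ in \eqref{EqnCP} arises because each of the roughly $p$ disks along a curve in $E$ is allowed extra points. We show instead that most of these disks are empty, and that the empty disks compensate for the crowded ones.

The first ingredient is a bound for a single disk that ignores the special fibre (Section \ref{SecZeros}). We eliminate the abelian integrals one at a time with a Rolle lemma. This scheme is due to Khovanskii \cite{Kh} over the reals; Gabrielov \cite{Gab} gave a complex local version, which was used over $\C((t))$ in \cite{BCN}. Our Rolle lemma uses slopes on annuli, as in \cite{Stoll,KRZ}, and a growth argument of Borel type that absorbs wild ramification.

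The second ingredient is a congruence modulo $p^2$ (Section \ref{SecFrob}). Along a curve in $E$, the occupied disks are zeros of a function of degree $O(p)$ that satisfies a simple differential equation. We build it from the Greenberg transform, a tool used for torsion points by Raynaud and Buium \cite{Ray,Buium} (see also \cite{DP}), and from the Frobenius cocycle of \cite{DI}. Stepanov's method then leaves $O(p^{2/3})$ occupied disks. The model for this last step is Heath-Brown's treatment of the truncated logarithm \cite{HB}.

This argument fails along elliptic curves of $X'$ tangent to the reduction of $V$. For those, Section \ref{SecElliptic} counts pairs of disks with a given difference, using the bound for a single disk on an auxiliary threefold.

\section{Notation and first remarks}\label{SecNotation}

\subsection{Local fields and models}
Let $K$, $\efrak$, $\kk$ be as above, with $q=p^\ffrak$, ring of integers $R$ and uniformizer $\varpi$. We normalize $|p|=1/p$. We fix an abelian scheme $\Acal/R$ of relative dimension $n$ and a closed subscheme $\Xcal$, smooth over $R$, with geometrically irreducible fibres of dimension $d$, where $1\le d<n$. This is the meaning of good reduction throughout. The generic fibres are $X\subseteq A$ and the special fibres are $X'\subseteq A'$. Invariant forms generate $\Omega^1_{\Xcal/R}$, so the relative canonical bundle $K_\Xcal$ is globally generated.

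If $X$ is a surface of general type, then $K_{X'}^2=c_1^2(X)>0$. Since $X'$ contains no rational curve, $K_{X'}$ is ample \cite[Lemma 3.12]{CP}.

\subsection{Isolated points}
For an invariant $1$-form $\omega$ on $A$, put $F_\omega=\langle\omega,\Log\rangle$. This is a homomorphism on $A(\C_p)$, it is analytic on each open residue polydisk, and $dF_\omega=\omega$. From now on $V$ is any subspace of $\Lie A$, and $W$ is its annihilator in $H^0(A,\Omega^1)$. The closed subgroup
$$\Sigma=\{P\in A(K):\Log P\in V\}$$
contains all torsion points of $A(K)$. It contains $\Gamma$ if $\Log G\subseteq V$.

Let $I$ be the set of points of $X(K)\cap\Sigma$ that are isolated common zeros on $X(\C_p)$ of the $F_\omega$ with $\omega\in W$. Let $N_x$ be the number of points of $I$ that reduce to $x\in X'(\kk)$. All our bounds will be proved for $I$.

\begin{lemma}\label{LemmaIsolated}
\begin{itemize}
\item[(a)] Let $I_0\subseteq I$ be finite. The tuples $(\omega_1,\dots,\omega_d)\in W^d$ for which every point of $I_0$ is an isolated common zero of the $F_{\omega_i}$ on $X(\C_p)$ are dense in $W^d$.
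\item[(b)] If $\dim V\le1$, then $X^\circ(K)\cap\Sigma\subseteq I$.
\item[(c)] If $A$ is geometrically simple and $d+\dim V\le n$, then $X(K)\cap\Sigma=I$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that the first $i-1$ functions cut out a set of dimension $d-i+1>0$ at each point of $I_0$. For each of its local irreducible components at these points, the $\omega\in W$ with $F_\omega=0$ on the component form a proper subspace. Choose $\omega_i$ outside these finitely many subspaces.

(b) If $P$ is not isolated, then $V\ne0$ and $X-P$ contains the exponential of a small lattice in $V$. The Zariski closure of this infinite group has positive dimension.

(c) Ax's theorem \cite{Ax,Kirby} states that if $\gamma\in A(\C_p[[t]])$ has $\gamma(0)=0$ and lies in no proper abelian subvariety, then $\C_p(\gamma,\Log\gamma)$ has transcendence degree at least $n+1$ over $\C_p$. A non-isolated point $P$ would give a non-constant arc $\gamma$ in $X-P$ with $\Log\gamma\in V\otimes\C_p[[t]]$. For this arc the transcendence degree is at most $d+\dim V\le n$.
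\end{proof}

\subsection{Hurwitz series}\label{SecHurwitz}
A series in $K[[t_1,\dots,t_d]]$ is \emph{Hurwitz} if its value and all its iterated partial derivatives at $0$ lie in $R$. These series form a ring, stable under differentiation and under substitution of Hurwitz series without constant term. By the chain rule, $d$ Hurwitz series without constant term and with linear part in $\mathrm{GL}_d(R)$ have a Hurwitz inverse. We call such a tuple a system of \emph{Hurwitz coordinates}.

Suppose that $\efrak<p-1$. Then $\varpi^m/m!$ tends to $0$, and it lies in $\varpi^2R$ for $m\ge2$. So every Hurwitz series $g$ satisfies
\begin{equation}\label{EqnHurwitz}
g(\varpi s)\equiv g(0)+\varpi\sum_i\partial_ig(0)\,s_i\pmod{\varpi^2R\langle s\rangle},
\end{equation}
where $R\langle s\rangle$ is the ring of restricted power series. In particular, Hurwitz coordinates define a bijection of $(\varpi R)^d$.

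\begin{lemma}\label{LemmaInjective}
Let $\efrak<p-1$, let $x\in X'(\kk)$, and let $\omega_1,\dots,\omega_d$ be invariant forms. Suppose that for each $j$ some scalar multiple of $\omega_1\wedge\dots\wedge\omega_j|_X$ extends to a form on $\Xcal$ that does not vanish at $x$. Then $(F_{\omega_1},\dots,F_{\omega_d})$ is injective on the points of $X(K)$ above $x$.
\end{lemma}
\begin{proof}
Fix such a point $P$, and expand $f_i=F_{\omega_i}-F_{\omega_i}(P)$ in local parameters of $\Xcal$ along $P$. The $f_i$ are scalar multiples of Hurwitz series without constant term. For each $j$, some multiple of $df_1\wedge\dots\wedge df_j$ has Hurwitz coefficients, one of which has unit constant term. We show by induction on $d$ that series with these properties have no common zero in $(\varpi R)^d$ other than $0$.

By the case $j=1$, a multiple of $f_1$ belongs to a system of Hurwitz coordinates, so we may assume $f_1=t_1$. The coefficients of $dt_1\wedge df_2\wedge\dots\wedge df_j$ are the maximal Jacobian minors of $f_2,\dots,f_j$ with respect to $t_2,\dots,t_d$. Hence the restrictions of $f_2,\dots,f_d$ to $t_1=0$ have the same properties.
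\end{proof}

\section{Zeros of $p$-adic abelian integrals}\label{SecZeros}

\subsection{A Rolle lemma}

\begin{lemma}\label{LemmaRolle}
Let $\rho<\rho'$ lie in $p^\Q$, and let $0<\ell\le\min\{1,\log(\rho'/\rho)\}$. Let $Z$ be a smooth affinoid curve over $\C_p$, and let $z:Z\to\{|z|\le\rho'\}$ be finite of degree $\nu\le B$. Let $f\in\Ocal(Z)$ be non-constant on each component, and put $h=df/dz$. Suppose that for all but finitely many $c\in\C_p$ the equation $h=c$ has at most $B$ solutions on $Z$. Then $f$ has at most $(4B/\ell)^2$ zeros with $|z|\le\rho$.
\end{lemma}
\begin{proof}
Put $s_0=\log\rho$ and $s_1=s_0+\ell$. For $s\in[s_0,s_1]$, let $v(s)\ge1$ be the supremum over $c$ of the number of zeros of $f-c$ with $\log|z|\le s$, counted with multiplicity. It is finite. Indeed, the norms of the functions $f-c$ are non-zero elements of a fixed finite-dimensional subspace of a Tate algebra. Such a subspace has an orthonormal basis, so its non-zero elements have bounded Weierstrass degree.

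Fix $c$ and put $g=f-c$. By simultaneous semistable reduction \cite[\S3]{CTT}, we can subdivide $[s_0,\log\rho']$ into finitely many intervals with the following property. Over the open annulus defined by each interval, $Z$ is a disjoint union of open annuli on which $g$ and $h$ are invertible. On one of these annuli choose a coordinate $t$ so that $|z|$, $|g|$, $|h|$ are constant multiples of $|t|^m$, $|t|^b$, $|t|^{b'}$, with $1\le m\le\nu$.

An invertible function of non-zero slope $\pm a$ takes each of its values $a$ times on the corresponding circle. Hence $-B\le b'\le B$, and $-v(s)\le b\le v(s)$ for $s\le s_1$ in the open interval. The Laurent series $t\,g_t/g$ has constant coefficient $b$ and norm at most $1$ along the skeleton of the annulus. The same holds for $t\,z_t/z$, with $m$ in place of $b$. Their quotient is $zh/g$, and $|a|\ge1/a$ for every positive integer $a$. So at the point of the skeleton with $\log|z|=s$,
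\begin{equation}\label{EqnLogDer}
v(s)^{-1}\le|zh/g|\le\nu\qquad\text{if }b\ne0.
\end{equation}

Let $\xi_s$ be the Gauss point of $\{\log|z|\le s\}$. Count its preimages in the Berkovich space of $Z$ with their local degrees. At each preimage, the degrees of the adjacent annuli on either side add up to the local degree. So we can list the preimages as $\xi_{s,1},\dots,\xi_{s,\nu}$, continuously in $s$. The functions
$$\phi_i(s)=\log|g(\xi_{s,i})|,\qquad\psi_i(s)=\log|(zh)(\xi_{s,i})|$$
are continuous and piecewise linear, and the slopes of $\psi_i$ are at most $B+1$.

Let $s_0\le s<s'\le s_1$. If $\phi_i$ is not constant on $[s,s']$, let $[u,u']$ be the smallest subinterval outside which it is locally constant. By continuity, \eqref{EqnLogDer} applies at $u$ and $u'$ with $v(s')$ in place of $v(s)$. So in all cases
$$\phi_i(s')-\phi_i(s)\le(B+1)(s'-s)+\log(\nu\,v(s')).$$
The sum $\sum_i\phi_i(s)$ is the logarithm of the absolute value of the norm of $g$ at $\xi_s$. It is convex, and its right slope at $s$ counts the zeros of $g$ with $\log|z|\le s$. Since $c$ was arbitrary,
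\begin{equation}\label{EqnGrowth}
v(s)\le2B^2+\frac{B\log(B\,v(s'))}{s'-s}.
\end{equation}

Put $\tau=(s_1-s)/\ell$ and $\mu=\sup_s\tau^2v(s)$, so that $1\le v(s_0)\le\mu<\infty$. For $s'=(s+s_1)/2$ we have $v(s')\le4\mu/\tau^2$. Multiply \eqref{EqnGrowth} by $\tau^2$, use $\tau\log(\tau^{-2})\le1$, and take the supremum. This gives
$$\mu\le2B^2+\frac{2B}{\ell}\bigl(\log(4B\mu)+1\bigr).$$
Write $y=4B/\ell$. Since $\log\mu+1\le\mu/y+\log y$ and $\log y\le3y/8$, we obtain $\mu\le y^2/8+\mu/2+3y^2/8$. Hence $\mu\le y^2$.
\end{proof}

\subsection{Several variables}

\begin{proposition}\label{PropLocal}
Let $Y$ be a smooth irreducible projective variety of dimension $d\ge1$ over $\C_p$, with a morphism $\varphi=(x_0:\dots:x_a):Y\to\mathbb{P}^a$. Let $M$ be a line bundle such that $M\otimes K_Y^{-1}$ and $M\otimes\varphi^*\Ocal(-1)$ are globally generated, and let $\delta\ge\max\{1,M^d\}$. Let $U$ be a union of connected components of the analytic space $\{\max_{i\ge1}|x_i/x_0|<1\}$, and let $U[\rho]$ be its part where this maximum is at most $\rho$.

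Let $f_1,\dots,f_d$ be analytic functions on $U$ whose differentials extend to regular $1$-forms on $Y$. Then they have at most $\Bcal(d,\efrak,\delta)$ isolated common zeros in $U[p^{-1/\efrak}]$.
\end{proposition}
\begin{proof}
Put $m_i=2^{i+1}-1$, $\rho_j=p^{-(j+1)/(\efrak(d+1))}$ and $\ell=1/(3d\efrak)$. Put $B_0=2^{d(d+3)/2}\delta$ and $B_j=(4B_{j-1}/\ell)^2$. A \emph{system of level $j$} is one of the form
$$f_1=c_1,\ \dots,\ f_j=c_j,\qquad\sigma_1=\dots=\sigma_{d-j}=0,$$
with $c_i\in\C_p$ and $\sigma_i\in H^0(Y,M^{\otimes m_i})$. We claim that it has at most $B_j$ non-degenerate solutions in $U[\rho_j]$. For $j=0$ this is B\'ezout's inequality for globally generated bundles \cite[\S12.2]{Fulton}, because $m_1\cdots m_dM^d\le B_0$.

Let $j\ge1$ and $k=d-j$, and fix finitely many non-degenerate solutions in $U[\rho_j]$. They persist under small perturbations of the system. Omit the equation $f_j=c_j$. As the other constants and the sections vary, the remaining equations define a smooth total space, since $M$ is globally generated. By Bertini--Sard in characteristic zero, after a small perturbation they cut out a smooth curve in $U[\rho_{j-1}]$ transversally. Let $Z$ be the union of the components on which $f_j$ is not constant. It contains the chosen solutions.

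The map $\varphi$ from $Z$ to the closed polydisk of radius $\rho_{j-1}$ is proper. A contracted component would be projective, and $f_j$ would be constant on it. So this map is finite and $Z$ is affinoid. A morphism of affinoids is finite if and only if its reduction is finite \cite[6.3.5]{BGR}. By Noether normalization of the reduction, there is a linear form $z=\sum_{i\ge1}a_ix_i/x_0$ with $|a_i|\le1$ such that $z:Z\to\{|z|\le\rho_{j-1}\}$ is finite. Put $h=df_j/dz$.

Choose $\tau\in H^0(Y,M)$ that vanishes on no component of $Z$, and put $g_i=\sigma_i/\tau^{m_i}$ and $m=\sum_{i\le k}(m_i+1)=m_{k+1}-3$. Then
$$x_0^2\,\tau^m\cdot df_1\wedge\dots\wedge df_{j-1}\wedge dg_1\wedge\dots\wedge dg_k\wedge(df_j-c\,dz)$$
is a global section of $K_Y\otimes\varphi^*\Ocal(2)\otimes M^{\otimes m}$. Multiply it by a fixed section of $M^{\otimes3}\otimes K_Y^{-1}\otimes\varphi^*\Ocal(-2)$ that vanishes on no component of $Z$. We obtain a section of $M^{\otimes m_{k+1}}$. Its restriction to $Z$ is $h-c$ times a section that is independent of $c$ and has finitely many zeros.

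So for all but finitely many $c$, the solutions of $h=c$ on $Z$ are non-degenerate solutions of a system of level $j-1$. There are at most $B_{j-1}$ of them. The same argument with the section $x_0(z-c)$ shows that $z$ has degree at most $B_{j-1}$. Lemma \ref{LemmaRolle}, applied to $f_j-c_j$, proves the claim.

Finally, take finitely many isolated zeros of $f=(f_1,\dots,f_d)$ in $U[\rho_d]$. They have disjoint neighbourhoods, each of which maps finitely onto a small polydisk around $0$. In characteristic zero these maps are generically \'etale. So for a general small $c$, each neighbourhood contains a non-degenerate solution of $f=c$. The number of zeros is therefore at most $B_d\le(16B_0/\ell^2)^{2^d}$. It remains to note that $144d^2\,2^{d(d+3)/2}\le2^{d^2+11}$.
\end{proof}

\subsection{Adding over residue disks}
We measure degrees on $X'$ with $\Mcal$, which is ample and globally generated.

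\begin{lemma}\label{LemmaPencil}
Let $Y\subseteq X'$ be closed and irreducible over $\kk$, of dimension $m$, and let $0\le i\le m$. Then $Y(\kk)$ is covered by $\kk$-irreducible subvarieties of $Y$ of dimension $i$, each of degree at most $\deg Y$, and of total degree at most $(q+1)^{m-i}\deg Y$.
\end{lemma}
\begin{proof}
If $m>i$, choose two sections of $\Mcal$ that are linearly independent over $\kk$ on $Y$. Every rational point of $Y$ lies on one of the $q+1$ members of their pencil. Each member has dimension $m-1$ and degree $\deg Y$. Now use induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
The bundle $\Mcal$ defines a finite morphism $\varphi:\Xcal\to\mathbb{P}^a_R$. Given $P\in X(K)$ above $x$, choose coordinates over $R$ with $\varphi(P)=(1:0:\dots:0)$. The residue polydisk $U$ of $x$ is then a component as in Proposition \ref{PropLocal}, and its $K$-points lie in $U[p^{-1/\efrak}]$. With Lemma \ref{LemmaIsolated}(a) we get
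\begin{equation}\label{EqnDisk}
N_x\le\Bcal\qquad\text{for all }x\in X'(\kk).
\end{equation}

In particular $I$ is finite. Assume that it is non-empty and that $\efrak<p-1$. Choose $\omega_1,\dots,\omega_d$ by Lemma \ref{LemmaIsolated}(a) with $I_0=I$. Since their integrals have an isolated common zero, $\omega_1\wedge\dots\wedge\omega_d\ne0$ on $X$.

Scale each $\omega_1\wedge\dots\wedge\omega_j|_X$ so that it extends to $\Xcal$ with non-zero reduction. The product of this reduction with $d-j$ suitable invariant forms is a non-zero section of $K_{X'}$. Its divisor has degree at most $\delta$, so it has at most $\delta(q+1)^{d-1}$ rational points by Lemma \ref{LemmaPencil}. Outside these $d$ divisors, Lemma \ref{LemmaInjective} gives $N_x\le1$. On them we use \eqref{EqnDisk}.
\end{proof}

\section{Frobenius lifts modulo $p^2$}\label{SecFrob}

In Sections \ref{SecFrob}--\ref{SecElliptic}, the extension $K/\Q_p$ is unramified and $p$ is odd. Let $W'$ be the reduction of $W\cap H^0(\Acal,\Omega^1_{\Acal/R})$, and let $V'\subseteq\Lie A'$ be its annihilator. Thus $\dim V'=\dim V$. Let $S\subseteq X'(\kk)$ be the reduction of $X(K)\cap\Sigma$.

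\subsection{Admissible curves}
Let $(\omega_i)$ be a basis of $W\cap H^0(\Acal,\Omega^1_{\Acal/R})$; we keep the same names for the reductions. Let $\nu:C\to X'$ be the normalization of a geometrically irreducible curve over $\kk$. Each $\omega_i$ gives a section $\nu^*\omega_i$ of $\nu^*\Omega^1_{X'}$, and we write $\nu^\bullet\omega_i$ for its image in $H^0(C,\Omega^1_C)$. We call the curve \emph{admissible} if there are $\lambda_i\in\kk(C)$ with
\begin{equation}\label{EqnAdmissible}
\sum_i\lambda_i\,\nu^*\omega_i=0,\qquad\sum_i\nu^\bullet\omega_i\otimes\lambda_i\ne0\ \text{ in }H^0(C,\Omega^1_C)\otimes_\kk\kk(C).
\end{equation}
This condition is unchanged by extending the constants, and we also use it for curves over $\kk^{alg}$.

\begin{proposition}\label{PropStepanov}
Suppose that the curve is admissible. Let $g$ be the genus of $C$ and put $N=3g+\deg\nu^*K_{X'}$. Then the set $S_C=\{x\in C(\kk):\nu(x)\in S\}$ satisfies
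$$\#S_C\le80\,N^{4/3}q\,p^{-1/3}.$$
\end{proposition}

Note that $g\ge1$ and $N\ge3g$. We may assume that there is a point $x_0\in S_C$. Let $L(a)=H^0(C,\Ocal(ax_0))$, so that $a/2\le\dim L(a)\le a$ for $a\ge N$.

Complete a maximal generically independent subset of the $\nu^*\omega_i$ to a generic basis by invariant forms. By Cramer's rule, the relations among the $\nu^*\omega_i$ are then spanned by vectors with entries in $H^0(C,\nu^*K_{X'})$. By Riemann--Roch, $\nu^*K_{X'}$ embeds in $\Ocal(Nx_0)$. So we may take $\lambda_i\in L(N)$ in \eqref{EqnAdmissible}.

\subsection{A function vanishing at the occupied disks}
Let $\Ccal$ be the Cartier operator.

\begin{lemma}\label{LemmaPsi}
Either $\#S_C\le2q/p+2gq^{1/2}$, or there are a function $\Psi\in L(2qN)$ vanishing on $S_C\smallsetminus\{x_0\}$ and differentials $\theta_i\in H^0(C,\Omega^1_C((N+1)x_0))$ such that
$$d\Psi=\sum_i\lambda_i^p\theta_i,\qquad\Ccal\theta_i=-\nu^\bullet\omega_i.$$
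\end{lemma}
\begin{proof}
After translating $\Xcal$ by a point of $\Sigma$, we have $\nu(x_0)=0$. Embed $C$ in its Jacobian $J$ using $x_0$, so that $\nu$ extends to a homomorphism $J\to A'$. Let $J_0\le J(\kk)$ be the preimage of the reduction of $\Sigma$. It contains $S_C$. Its index is a power of $p$, because points of order prime to $p$ lift to torsion points. Write $\Fr_q$ for the $q$-Frobenius.

Suppose that $J_0$ lies in a subgroup $J_1$ of index $p$. Then $\Fr_q-1$ induces an \'etale isogeny $J/J_1\to J$ of degree $p$, whose fibres over $J_1$ consist of rational points. Its pull-back to $C$ is a geometrically irreducible curve of genus $p(g-1)+1$ with at least $p\cdot\#S_C$ rational points. Weil's bound gives the first alternative. From now on we assume $J_0=J(\kk)$.

\emph{The Greenberg transform.} We recall the following facts; see \cite{Buium,DI}. The $\kk$-scheme $\Gr(\Xcal)$ represents $B\mapsto\Xcal(\mathbb{W}_2(B))$, where $\mathbb{W}_2$ denotes Witt vectors of length two. Thus $\Gr(\Xcal)(\kk)=\Xcal(R/p^2)$. It is a torsor over $X'$ under the Frobenius pull-back of $T_{X'}$. Likewise, $\Gr(\Acal)$ is an extension of $A'$ by the Frobenius twist of $\Lie A'$.

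A local section $s$ of $\Gr(\Xcal)\to X'$ is a homomorphism $a\mapsto(\bar a,\dot a)$ into Witt vectors, or equivalently a lift $\phi(a)=a^p+p\dot a$ of Frobenius modulo $p^2$. Let $\tilde s$ be a second section, with second component $\ddot a$. For $\omega=\sum a_l\,dt_l$ in \'etale coordinates, put
$$\zeta_s(\omega)=p^{-1}\phi^*\omega=\sum_la_l^p\,(t_l^{p-1}dt_l+d\dot t_l),\qquad\langle\omega,s-\tilde s\rangle=\sum_la_l^p\,(\dot t_l-\ddot t_l).$$
Both expressions are independent of the coordinates, and
\begin{equation}\label{EqnDI}
\zeta_s(\omega)-\zeta_{\tilde s}(\omega)=d\langle\omega,s-\tilde s\rangle,\qquad\Ccal\zeta_s(\omega)=\omega.
\end{equation}
Both are linear in the $a_l^p$. So the first relation in \eqref{EqnAdmissible} gives
\begin{equation}\label{EqnKill}
\sum_i\lambda_i^p\,\nu^\bullet\zeta_s(\omega_i)=0,\qquad\sum_i\lambda_i^p\,\nu^*\langle\omega_i,s-\tilde s\rangle=0.
\end{equation}

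\emph{An algebraic splitting.} Pull $\Gr(\Acal)$ back to $J$ and push it out along $\langle\omega_i,\cdot\rangle$. This gives an extension $\Ecal_i$ of $J$ by $\Ga$. Let $\Sigma_i\le\Ecal_i(\kk)$ be the image of $\Sigma\times_{A'(\kk)}J(\kk)$. It surjects onto $J(\kk)$, since $J_0=J(\kk)$. A point $P\in\Sigma$ that reduces to $0$ has image $(F_{\omega_i}(P)/p)^p=0$ in $\Ga(\kk)$, by \eqref{EqnHurwitz}. So $\Sigma_i\to J(\kk)$ is bijective.

Consequently $\Ecal_i/\Sigma_i$ is an extension of $J/J(\kk)$ by $\Ga$. We identify $J/J(\kk)$ with $J$ by $\Fr_q-1$. Then $\Fr_q-1$ induces a $J$-morphism $\Lambda_i:\Ecal_i/\Sigma_i\to\Ecal_i$ with
$$\Lambda_i(y+a)=\Lambda_i(y)+a^q-a\quad(a\in\Ga),\qquad\Lambda_i\bigl((\Ecal_i/\Sigma_i)(\kk)\bigr)\subseteq\Sigma_i.$$
Since $H^1(C,\Ocal(Nx_0))=0$, the $\Ga$-torsor $(\Ecal_i/\Sigma_i)|_C$ has a section $y_i$ away from $x_0$ with a pole of order at most $N$ at $x_0$.

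\emph{The function.} A local section $s$ of $\Gr(\Xcal)\subseteq\Gr(\Acal)$ induces a local section of $\Ecal_i|_C$. Define the rational function $b_{i,s}=s-\Lambda_i(y_i)$ on $C$, and put
$$\Psi=\sum_i\lambda_i^p\,b_{i,s},\qquad\theta_i=db_{i,s}-\nu^\bullet\zeta_s(\omega_i).$$
We have $b_{i,s}-b_{i,\tilde s}=\nu^*\langle\omega_i,s-\tilde s\rangle$. By \eqref{EqnDI} and \eqref{EqnKill}, $\Psi$ and $\theta_i$ are independent of $s$ and satisfy the two identities of the lemma. In particular they are regular away from $x_0$. If $s$ is defined at $\nu(x_0)$, then near $x_0$ the function $b_{i,s}$ is the sum of a regular function and $a-a^q$, where $a$ has a pole of order at most $N$. This gives the bounds on the poles.

Finally, let $x\in S_C\smallsetminus\{x_0\}$, and take $P\in X(K)\cap\Sigma$ above $\nu(x)$. Then $\Lambda_i(y_i(x))$ is the element of $\Sigma_i$ above $x$, namely the image of $(P,x)$. The points $s(\nu(x))$ and $P$ of $\Xcal(R/p^2)$ differ by $p\,w$ with $w\in T_{\nu(x)}X'$. So $b_{i,s}(x)=\omega_i(w)^p$, and $\Psi(x)=(\sum_i\lambda_i(x)\omega_i(w))^p=0$.
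\end{proof}

\subsection{Stepanov's method}

\begin{proof}[Proof of Proposition \ref{PropStepanov}]
The first alternative of Lemma \ref{LemmaPsi} implies the result. So does Weil's bound for $C$ if $p\le1875N$. In the remaining case, let $u\ge1$ be the largest integer with $1875u^3N<p$, and put $\ell=25u$ and $m=25u^2$. Then $3\ell mN<p$ and $1/u\le25(N/p)^{1/3}$.

Let $\Ocal=\bigcup_aL(a)$, and let $\Ocal^p$ be its subring of $p$-th powers. The space $L(p-1)$ has a basis whose pole orders are distinct modulo $p$. Hence
\begin{equation}\label{EqnInj}
\text{multiplication }L(p-1)\otimes_\kk\Ocal^p\to\Ocal\text{ is injective.}
\end{equation}
By Riemann--Roch there is a non-zero derivation $\partial\in H^0(C,T_C((3g-2)x_0))$. It has at most $g$ zeros away from $x_0$, it maps $L(a)$ into $L(a+N)$, and $\theta_i(\partial)\in L(2N)$. On the polynomial ring $(\Ocal\otimes_\kk\Ocal^p)[Y]$ define the derivation
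$$\xi=\partial\otimes1+\Theta\,\frac{\partial}{\partial Y},\qquad\Theta=\sum_i\theta_i(\partial)\otimes\lambda_i^p.$$
Let $\ev$ be the homomorphism to $\Ocal$ given by multiplication and $Y\mapsto\Psi$. Then $\ev\circ\,\xi=\partial\circ\ev$.

For $0\le j<\ell$, let $L_j\subseteq\Ocal^p$ be the span of the products $b^pc^q$ with $b\in L((\ell-j)N)$ and $c\in L(\ell N)$. The spaces
$$\Pcal(a)=\bigoplus_{0\le j<\ell}\bigl(L(aN)\otimes L_j\bigr)Y^j$$
satisfy $\xi\Pcal(a)\subseteq\Pcal(a+2)$.

\emph{Construction.} We look for a non-zero $Q\in\Pcal(m)$ such that $\ev((\xi^kQ)|_{Y=0})$ vanishes on $C(\kk)\smallsetminus\{x_0\}$ for all $k<m$. On this set $c^q=c$. If $q=p$, each of these $m$ functions agrees on the set with an element of $L(5mN)$. This gives at most $5m^2N$ linear conditions, while $\dim\Pcal(m)\ge m\ell^2N^2/4$.

If $q>p$, each function agrees on the set with an element of the span of $L(4mN)\cdot L(\ell N)^p$. This gives at most $4m^2\ell N^2$ conditions. By \eqref{EqnInj} we have $\dim L_j\ge(\ell-j)\ell N^2/4$, so $\dim\Pcal(m)\ge m\ell^3N^3/16$. Since $\ell^2N\ge75m$, a non-zero $Q$ exists in both cases.

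\emph{Non-vanishing.} We claim that $\ev Q\ne0$. The fraction field $\mathbb{K}$ of $\Ocal\otimes\Ocal^p$ is the function field of $C$ over the constant field $\kk(C)^p$. Over the perfect closure of this constant field, the Cartier operator sends $\sum\theta_i\otimes\lambda_i^p$ to $-\sum\nu^\bullet\omega_i\otimes\lambda_i$. This is non-zero by \eqref{EqnAdmissible}. So the form is not exact, that is, $\Theta\notin(\partial\otimes1)\mathbb{K}$.

The $\mathbb{K}$-span of the $\xi^kQ$ is stable under $\xi$, and has a basis $Q,\dots,\xi^{t-1}Q$ with $t\le\ell$. Let $Y^j+aY^{j-1}+\cdots$ be a monic element of least degree in this span. Its image under $\xi$ has smaller degree, so it is zero. If $j\ge1$, this gives $j\Theta+(\partial\otimes1)a=0$, which is impossible because $j<p$. So the span contains $1$.

By Cramer's rule, a non-zero $t\times t$ minor $D$ of the matrix of coefficients of $Q,\dots,\xi^{t-1}Q$ is a combination of these polynomials over $\Ocal\otimes\Ocal^p$. If $\ev Q=0$, then every $\ev(\xi^kQ)$ vanishes, and so $\ev D=0$. But $D\in L(3\ell mN)\otimes\Ocal^p$, which contradicts \eqref{EqnInj}.

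\emph{Conclusion.} The non-zero function $\Phi=\ev Q$ lies in $L(mN+3q\ell N)$. Since $\Psi$ vanishes on $S_C\smallsetminus\{x_0\}$, so does $\partial^k\Phi$ for every $k<m$. As $m<p$, the function $\Phi$ has a zero of order at least $m$ at each of these points where $\partial$ does not vanish. Hence
$$\#S_C\le1+g+N+3qN/u\le80\,N^{4/3}q\,p^{-1/3}.\qedhere$$
\end{proof}

\section{The tangency locus}\label{SecTangency}

\subsection{Degrees}
A quantity is \emph{bounded} if it is at most $(2\deg_HX)^{c'}$, with $c'$ effectively computable from $n$ alone. We say that $p$ is \emph{large} if it exceeds a suitable bounded quantity.

The bundle $L=\Ocal(3H)$ extends to a very ample bundle on $\Acal$. From now on we take $\Mcal=K_\Xcal\otimes L$, which is very ample. Applying the genus bound to a general curve section of $X$ gives $K_X\cdot L^{d-1}\le(L^d)^2$. The Khovanskii--Teissier inequality gives $\Mcal^d(L^d)^{d-1}\le(\Mcal\cdot L^{d-1})^d$ on $X$. So $\delta$ and $\Bcal$ are bounded. A curve of bounded degree has bounded arithmetic genus, hence boundedly many singular points.

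Define
$$E=\{x\in X':T_xX'\cap V'\ne0\}.$$
Outside $E$, the space $W'$ spans the cotangent space of $X'$. So Lemma \ref{LemmaInjective} gives
\begin{equation}\label{EqnOutside}
\#I-\#X'(\kk)\le\sum_{x\in E(\kk)}(N_x-1).
\end{equation}

The set $E$ is cut out by sections of $K_{X'}$, hence by sections of $\Mcal$. By B\'ezout's inequality its components have bounded total degree. If a $\kk$-irreducible component is not geometrically irreducible, its rational points lie in the pairwise intersections of its geometric components. Replace it by the union of these intersections and repeat. After at most $d+1$ rounds we obtain geometrically irreducible $\kk$-subvarieties $Y_j\subseteq E$, of bounded total degree, that cover $E(\kk)$. They include every geometric component of $E$ that is defined over $\kk$.

\subsection{Curves in the tangency locus}

\begin{lemma}\label{LemmaCurves}
Let $C\subseteq E$ be an irreducible curve over $\kk^{alg}$ of bounded degree, and let $p$ be large.
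\begin{itemize}
\item[(a)] If $A'$ is geometrically simple and $d+\dim V\le n$, then $C$ is admissible.
\item[(b)] If $X$ is a surface of general type and $\dim V\le1$, then either $C$ is admissible, or it is a translate of an elliptic curve with Lie algebra $V'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $B$ be the abelian subvariety generated by $C-C$. If $p>(H\cdot C)^n$, then invariant forms on $B$ pull back injectively to the normalization of $C$, by \cite[Lemma 5.4]{CP}. So the kernel of $\nu^\bullet$ on the invariant forms of $A'$ is the annihilator of $\Lie B$.

Let $T$ be the tangent space of $X'$ at the generic point of $C$. Over the function field of $C$, the relations among the $\nu^*\omega_i$ form the annihilator of $T+V'$. Thus $C$ is admissible unless $\Lie B\subseteq T+V'$.

In (a) we have $B=A'$, while $\dim(T+V')<n$ because $C\subseteq E$. In (b) the space $V'$ is a line contained in $T$. The plane $T$ is not constant along $C$, because $K_{X'}\cdot C>0$. So if $T$ contains the constant space $\Lie B+V'$, then $\Lie B=V'$.
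\end{proof}

\subsection{Point counting}
By \cite{CM}, a geometrically irreducible affine variety over $\kk$ of dimension $m\ge1$ and degree $D$ has at least $q^m-D^2q^{m-1/2}-5D^{13/3}q^{m-1}$ rational points when $q>2(m+1)D^2$. Hence, for large $p$,
\begin{equation}\label{EqnLW}
\#Y_j(\kk)\ge\tfrac12\,q^{\dim Y_j}.
\end{equation}

\begin{proposition}\label{PropCompensate}
Let $p$ be large. Suppose that every irreducible curve in $E$ of degree at most $\max_j\deg Y_j$ is admissible, and that some $Y_j$ has positive dimension. Then $\#I\le\#X'(\kk)$.
\end{proposition}
\begin{proof}
Let $m=\max_j\dim Y_j$. By Lemma \ref{LemmaPencil}, $E(\kk)$ is covered by boundedly many points and by $\kk$-irreducible curves of degree at most $\max_j\deg Y_j$. The number of these curves is at most a bounded multiple of $q^{m-1}$. Those that are not geometrically irreducible have boundedly many rational points. To the smooth points of the others we apply Proposition \ref{PropStepanov}.

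So $\#(S\cap E)$ is at most a bounded multiple of $q^mp^{-1/3}$. By \eqref{EqnDisk} and \eqref{EqnLW}, for large $p$,
$$\sum_{x\in E(\kk)}N_x\le\Bcal\cdot\#(S\cap E)\le\tfrac12q^m\le\#E(\kk).$$
We conclude by \eqref{EqnOutside}.
\end{proof}

\section{Elliptic curves in the special fibre}\label{SecElliptic}

\begin{proposition}\label{PropElliptic}
Let $X$ be a surface of general type, let $\dim V=1$, and let $p$ be large. Let $C\subseteq X'$ be a curve over $\kk$ of bounded degree that is a translate of an elliptic curve with Lie algebra $V'$. Then $\sum_{x\in C(\kk)}(N_x-1)$ is at most a bounded quantity.
\end{proposition}

The proof occupies this section.

\subsection{Local expressions}
The forms in $W'$ generate the conormal bundle of $C$ in $X'$. Its degree $K_{X'}\cdot C$ is positive and less than $p$. So there are integral forms $\omega_1,\omega_2\in W$ whose ratio along $C$ is a non-constant separable function. By Lemma \ref{LemmaIsolated}(a), we may also assume that every point of $I$ is an isolated common zero of their integrals. Let $\omega_0$ be an integral invariant form whose reduction is non-zero on $V'$. Write $F_i=F_{\omega_i}$.

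The form $\omega_0\wedge\omega_1$ on $\Xcal$ does not vanish at the generic point of $C$. Let $\partial_0,\partial_1$ be the rational vector fields dual to $\omega_0,\omega_1$. Define rational functions $\alpha$, $\mu$, $\gamma$ by
$$\omega_2=\alpha\,\omega_0+\mu\,\omega_1,\qquad\gamma=\partial_0\mu=\partial_1\alpha.$$
The last equality holds because the three forms are closed. Along $C$ we have $\alpha=0$, the function $\mu$ is the ratio chosen above, and $\partial_0$ is tangent to $C$. Hence $\gamma|_C\ne0$.

Let $C^\circ\subseteq C$ be the open set where $\omega_0\wedge\omega_1$ and $\gamma$ do not vanish. It omits boundedly many points. Near $C^\circ$, the scheme $\mathscr{D}=\{\alpha=0\}$ is smooth over $R$ with special fibre $C^\circ$. Let $k\in\{1,2,\dots,\infty\}$ be the order of vanishing of $\partial_0\alpha|_{\mathscr{D}}$ along $C^\circ$. For $x\in C^\circ$ we can write
\begin{equation}\label{EqnODE}
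\partial_0\alpha=\sigma\alpha+p^k\beta,\qquad\sigma,\beta\in\Ocal_{\Xcal,x},
\end{equation}
with $p^\infty=0$. If $k<\infty$, then $\beta$ restricts to a well-defined non-zero regular function on $C^\circ$.

Let $P\in I$ lie above $x\in C^\circ(\kk)$. The functions $z=F_0-F_0(P)$ and $w=F_1$ are Hurwitz coordinates at $P$. In them, $F_2$ is a Hurwitz series $\Phi(z,w)$ with $\Phi(0,0)=0$, $\Phi_z=\alpha$ and $\Phi_w=\mu$. Put $j(P)=\min\{v_p(\alpha(P)),k\}$. By \eqref{EqnODE}, the ideal $(\alpha,p^k)$ is stable under $\partial_0$. Therefore
\begin{equation}\label{EqnLeaf}
\alpha(z,0)\text{ and }\Phi(z,0)\text{ are $p^{j(P)}$ times Hurwitz series.}
\end{equation}
Since $P$ is isolated, $j(P)<\infty$. If $v_p(\alpha(P))=j(P)$, then $p^{-j(P)}\Phi(z,0)$ is a Hurwitz coordinate, and so $N_x=1$. Thus
\begin{equation}\label{EqnDouble}
N_x\ge2\quad\text{implies}\quad k<\infty\ \text{ and }\ v_p(\alpha(P))>k.
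\end{equation}

\subsection{Pairs of disks}
For $i=1,2$ let $S_i=\{x\in C^\circ(\kk):N_x\ge i\}$. We may assume that $S_2$ is non-empty, so $k<\infty$. For each $y\in S_1$, fix a point $P_y\in I$ above $y$ and put $j=j(P_y)$. Let $\epsilon_y$ and $\upsilon_y$ be the residues of $p^{k-j}$ and $p^{-j}\alpha(P_y)$; they are not both zero. Define a function on $C^\circ$ by
$$h_y=\epsilon_y\,\beta\cdot(\mu(y)-\mu)-\upsilon_y\,\gamma.$$

\begin{lemma}\label{LemmaH}
For all but boundedly many $y\in S_1$, the function $h_y$ has at most $4c_1^2(X)$ zeros.
\end{lemma}
\begin{proof}
If $h_y=0$, then $\epsilon_y=1$, $\upsilon_y\ne0$ and $\gamma/\beta=(\mu(y)-\mu)/\upsilon_y$. Since $1$ and $\mu$ are linearly independent on $C$, this identity determines $\mu(y)$. So it holds for boundedly many $y$.

Otherwise $h_y$ is the non-zero reduction of a $K$-linear combination of $\partial_0\alpha$, $\mu\,\partial_0\alpha$ and $\gamma$ that is regular on $\mathscr{D}$ near $C^\circ$. By Weierstrass preparation, each zero of $h_y$ lifts to an isolated zero of this combination on the divisor of $\omega_1\wedge\omega_2$ in $X$. Multiplying the combination by $(\omega_0\wedge\omega_1)^4$ gives a global section of $4K_X$. So there are at most $4K_X^2$ such zeros.
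\end{proof}

\begin{lemma}\label{LemmaPairs}
For each $a\in A'(\kk)$, there are boundedly many pairs $(x,y)\in S_2\times S_1$ with $y-x=a$ and $h_y(x)\ne0$.
\end{lemma}
\begin{proof}
Fix $\tilde a\in A(K)$ above $a$. We show that above each such pair there is a non-degenerate solution $(Q,Q')\in X(K)^2$ of
\begin{equation}\label{EqnSystem}
\alpha(Q)=0,\qquad F_0(Q'-Q)=F_0(\tilde a),\qquad F_1(Q'-Q)=F_2(Q'-Q)=0.
\end{equation}

Use the coordinates $(z,w)$ at $P_x$ and $(z',w')$ at $P_y$, and let $\Phi$ and $\Phi'$ be the two expansions of $F_2$. The equations for $F_0$ and $F_1$ say that $z'=z+pb$ and $w'=w$, where $pb=F_0(\tilde a-P_y+P_x)\in pR$. Substitute $z=ps$ and $w=p^{k+1}u$. Every Hurwitz series $g$ satisfies
$$g(ps,p^{k+1}u)\equiv g(ps,0)+p^{k+1}g_w(0,0)\,u\pmod{p^{k+2}R\langle s,u\rangle}.$$
Combine this with \eqref{EqnHurwitz} and \eqref{EqnODE}--\eqref{EqnDouble}. With $j=j(P_y)\le k$, we get
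\begin{align*}
\alpha(z,w)&\equiv\alpha(P_x)+p^{k+1}\bigl(\beta(x)s+\gamma(x)u\bigr)&&\pmod{p^{k+2}},\\
\Phi(z,w)&\equiv p^{k+1}\mu(x)u&&\pmod{p^{k+2}},\\
\Phi'(z',w')&\equiv p\,\alpha(P_y)(s+b)+p^{k+1}\mu(y)u&&\pmod{p^{j+2}}.
\end{align*}
So $\alpha/p^{k+1}$ and $(\Phi'-\Phi)/p^{j+1}$ lie in $R\langle s,u\rangle$. Their reductions are affine functions with linear part
$$\begin{pmatrix}\beta(x)&\gamma(x)\\ \upsilon_y&\epsilon_y(\mu(y)-\mu(x))\end{pmatrix}.$$
The determinant is $h_y(x)\ne0$, and Hensel's lemma gives the required solution.

Now let $D$ be the normalization of one of the boundedly many components of the divisor of $\omega_1\wedge\omega_2$ on $X_{\C_p}$. Embed $\Acal$ by $L$, with the origin at $(1:0:\dots:0)$. On $Y=D\times X$ put $\varphi(Q,Q')=Q'-Q-\tilde a$ and $M=K_Y\otimes\varphi^*L$. The bundle $K_Y$ is globally generated, and $D$ has bounded degree and genus. By the parallelogram law, $2(L\boxtimes L)-\varphi^*L$ is nef. So $M^3$ is bounded.

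Let $U\subseteq Y$ be the preimage under $\varphi$ of the residue polydisk of the origin. The three functions $F_i(Q'-Q)$ are analytic on $U$, and their differentials extend to regular forms on $Y$. Each of the solutions of \eqref{EqnSystem} found above lies in $U[1/p]$ for some $D$, and is there an isolated solution of the last three equations. Proposition \ref{PropLocal} bounds their number.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropElliptic}]
The differences of points of $C(\kk)$ take $\#C(\kk)$ values. By Lemmas \ref{LemmaH} and \ref{LemmaPairs}, there is a bounded $b$ such that
$$(\#S_1-b)(\#S_2-b)\le b\cdot\#C(\kk)\qquad\text{if }\#S_1>b.$$
If $\#S_1-b\le\#C(\kk)/\Bcal$, then $\sum_{x\in S_1}N_x\le\#C(\kk)+b\Bcal$ by \eqref{EqnDisk}. Otherwise $\#S_2\le b+b\Bcal$, and $\sum_{x\in S_1}N_x\le\#C(\kk)+\Bcal\cdot\#S_2$. The points of $C\smallsetminus C^\circ$ contribute a bounded amount.
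\end{proof}

\section{The main result}

\subsection{Statement and first steps}
We keep the notation of Section \ref{SecNotation}.

\begin{theorem}[Main result]\label{ThmMain}
There is an effectively computable $c=c(n)$ such that the following holds, with $\Delta=(2\deg_HX)^c$. Let $p$ be any prime and let $K/\Q_p$ be unramified. Assume one of the following:
\begin{itemize}
\item[(i)] $X$ is a surface of general type and $\dim V\le1$.
\item[(ii)] $A'$ is geometrically simple and $\dim V\le n-d$.
\end{itemize}
Then $\#I\le\#X'(\kk)+\Delta^\ffrak$. If $p>\Delta$, then $\#I\le\#X'(\kk)+\Delta$. If $p>\Delta$, $d=2$, $\dim V=n-2$ and $X'$ contains no elliptic curve over $\kk^{alg}$, then
\begin{equation}\label{EqnSharp}
\#I\le\#X'(\kk)+2c_1^2(X).
\end{equation}
\end{theorem}

Theorems \ref{ThmA} and \ref{ThmB} follow by taking $V\supseteq\Log G$, of dimension $1$ in case (i) and $n-d$ in case (ii), and applying Lemma \ref{LemmaIsolated}. Here we use that abelian subvarieties specialize. Thus $A$ is geometrically simple if $A'$ is, and $X$ contains no elliptic curve if $X'$ contains none.

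\begin{proof}[Proof of the first two bounds]
By \eqref{EqnDisk} and Lemma \ref{LemmaPencil} we always have $\#I\le\Bcal\,\delta\,(q+1)^d$. This settles the primes that are not large. So let $p$ be large.

In case (ii), Lemma \ref{LemmaCurves} and Proposition \ref{PropCompensate} give $\#I\le\#X'(\kk)$ unless all the $Y_j$ are points. In that event $\#E(\kk)$ is bounded, and we conclude by \eqref{EqnDisk} and \eqref{EqnOutside}.

In case (i) we have $E\ne X'$. Otherwise $V'$ would give a nowhere vanishing vector field on $X'$, so that $c_2(X)=c_2(X')=0$. But $c_2>0$ for surfaces of general type in characteristic zero \cite[Chapter VII]{BHPV}. So the $Y_j$ are points and curves. Up to a bounded error, the right side of \eqref{EqnOutside} is the sum over these curves $C$ of $\sum_{x\in C(\kk)}(N_x-1)$.

If $C$ is admissible, this inner sum is at most $0$, by Proposition \ref{PropStepanov}, \eqref{EqnDisk} and \eqref{EqnLW}. If not, Lemma \ref{LemmaCurves} and Proposition \ref{PropElliptic} show that it is at most a bounded quantity.
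\end{proof}

\subsection{The error term for surfaces}
Assume the hypotheses of \eqref{EqnSharp}, with $p$ large. The integral forms in $W$ have a basis $\omega_1,\omega_2$, and $E$ is the zero set of $\omega_1\wedge\omega_2$ on $X'$. By Lemma \ref{LemmaCurves} and Proposition \ref{PropCompensate}, we may assume that no geometric component of $E$ is defined over $\kk$. In particular $E\ne X'$, and $\omega_1\wedge\omega_2$ defines a canonical divisor $D=\sum a_jC_j$ over $\kk^{alg}$.

Let $\nu_j$ be the normalization map of $C_j$. Since $C_j$ is admissible, $\nu_j^\bullet$ kills at most one line of $W'$. As $p$ is large, we can choose the basis so that $\nu_j^\bullet\omega_1\ne0$ for all $j$. The number
$$m(x)=\sum_ja_j\sum_{y\in\nu_j^{-1}(x)}\bigl(\ord_y(\nu_j^\bullet\omega_1)+1\bigr)$$
is then bounded. It is the expression that Caro and Pasten use in rank one \cite[Theorem 4.4]{CP}. The next lemma shows that it controls a residue disk in every rank.

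\begin{lemma}\label{LemmaMult}
For $x\in E(\kk)$ we have $N_x\le1+m(x)$.
\end{lemma}
\begin{proof}
Take $P\in I$ above $x$, and local parameters $t_1,t_2$ of $\Xcal$ along $P$. Let $f_i\in\kk[t]$ be the reduction of the Taylor polynomial of $F_{\omega_i}$ of degree $p-1$. Then $df_i\equiv\omega_i\bmod\mfrak^{p-1}$, where $\mfrak=(t_1,t_2)$.

Since $p>m(x)+1$, the function $f_1$ has order $\ord_y(\nu_j^\bullet\omega_1)+1$ at each $y$ above $x$. So $f_1=0$ meets $D$ at $x$ with multiplicity $m(x)$. The Jacobian determinant $\{f_1,f_2\}$ agrees with an equation of $D$ modulo $\mfrak^{p-1}$. By Nakayama's lemma,
$$\dim\kk[[t]]/(f_1,\{f_1,f_2\})=m(x).$$

Factor $f_1=g_1\cdots g_b$ into irreducible series over $\kk^{alg}$, and let $\ord_i$ be the valuation of the branch $g_i=0$. On this branch $\{f_1,f_2\}=\{g_i,f_2\}\prod_{l\ne i}g_l$, and this is non-zero. The form $df_2/\{g_i,f_2\}$ is the standard generator of the dualizing module of the branch, so it has no zero on the normalization. Hence $\ord_i\{g_i,f_2\}\ge\ord_if_2-1$. Put $r=\dim\kk[[t]]/(f_1,f_2)=\sum_i\ord_if_2$. Summing over the branches gives
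$$m(x)\ge r-b+b(b-1)\ge r-1.$$

It remains to show that $N_x\le r$. Suppose that there are $r+1$ common zeros in $(pR)^2$, and let $B$ be the image of $R[t]$ in $R^{r+1}$ under evaluation at them. Then $B/pB$ is local of length $r+1$, so every monomial of degree $a$ lies in $p^{\lfloor a/(r+1)\rfloor}B$. The coefficients of degree $a$ of $F_{\omega_i}$ lie in $a^{-1}R$.

We may assume $p\ge2(r+1)$. Then $\lfloor a/(r+1)\rfloor>v_p(a)$ for $a\ge p$, so all terms of $F_{\omega_i}$ of degree at least $p$ lie in $pB$. Since $F_{\omega_i}=0$ in $B$, both $f_1$ and $f_2$ vanish in $B/pB$. This contradicts the definition of $r$.
\end{proof}

\begin{proof}[Proof of \eqref{EqnSharp}]
Let $C_j^\sigma\ne C_j$ be a Galois conjugate of $C_j$. It passes through every rational point of $C_j$. So at most $C_j\cdot C_j^\sigma$ branches of $C_j$ are centred at rational points. It also has multiplicity $a_j$ in $D$, whence $a_j(C_j^2+C_j\cdot C_j^\sigma)\le D\cdot C_j$. By adjunction, $\nu_j^\bullet\omega_1$ has at most $D\cdot C_j+C_j^2$ zeros, counted with multiplicity. Since $D$ is nef,
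$$\sum_{x\in E(\kk)}m(x)\le\sum_ja_j\bigl(D\cdot C_j+C_j^2+C_j\cdot C_j^\sigma\bigr)\le\sum_j(a_j+1)\,D\cdot C_j\le2D^2=2c_1^2(X).$$
Lemma \ref{LemmaMult} and \eqref{EqnOutside} complete the proof of Theorem \ref{ThmMain}.
\end{proof}

\subsection{An example}\label{SecExample}
Let $p\ge7$ with $p\equiv\pm2\bmod5$. Let $C$ be the curve $y^2=x^5+1$ over $\Q_p$, embedded in its Jacobian $J$ using the point at infinity. The map $x\mapsto x^5$ is bijective on $\F_p$ and on $\F_{p^2}$. So $\#C'(\F_p)=p+1$ and $\#J'(\F_p)=p^2+1$, and therefore $J(\Q_p)\simeq J'(\F_p)\times(p\Z_p)^2$.

Put $\omega=(1-3p^2x)\,dx/y$. The function $F_\omega$ maps $J(\Q_p)$ into $p\Z_p$, and its kernel is the closure of a finitely generated group $G_0$ of rank one. The reduction of $\omega$ vanishes only at infinity. By \eqref{EqnHurwitz}, $F_\omega$ has exactly one zero in each of the other $p$ residue disks of $C(\Q_p)$. At infinity take $x=t^{-2}$. Then $\omega=-2(t^2-3p^2)(1+t^{10})^{-1/2}dt$ and
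$$F_\omega(ps)\equiv-\tfrac23p^3(s^3-9s)\pmod{p^4}.$$
So this disk contains three zeros.

Now take $X=C^d\subseteq A=J^d$ and $G=G_0^d$. Then $\rk G=n-d$, the canonical bundle of $X$ is ample, $X^\circ=X$, and all points of $X(\Q_p)\cap\Gamma$ are isolated. The degrees of $X$ do not depend on $p$, but
$$\#X(\Q_p)\cap\Gamma=(p+3)^d\ge\#X'(\F_p)+2d\,(p+1)^{d-1}.$$

\section{Applications for rational points}

Taking $V$ to be the span of the logarithms of the Mordell--Weil group in Theorem \ref{ThmMain}, and using Lemma \ref{LemmaIsolated}, we obtain the following.

\begin{corollary}
Let $X\subseteq A$ and $H$ be defined over a number field $F$. Consider an unramified place of good reduction, with residue field $\kk$ of degree $\ffrak$ over its prime field. Suppose either that $X$ is a surface of general type and $\rk A(F)\le1$, or that $A'$ is geometrically simple and $\rk A(F)\le n-d$. Then
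$$\#X^\circ(F)\le\#X'(\kk)+\Delta^\ffrak.$$
\end{corollary}

\begin{corollary}
Let $C/\Q$ be a smooth projective curve of genus $g\ge3$ whose Jacobian has rank at most $g-2$. Let $p$ be a prime of good reduction, larger than an effective constant that depends only on $g$. Suppose that $C'$ is not hyperelliptic over $\F_p^{alg}$ and has geometrically simple Jacobian. Then
$$\#C^{(2)}(\Q)\le\#(C')^{(2)}(\F_p)+2(4g-9)(g-1).$$
\end{corollary}
\begin{proof}
We may assume that $C^{(2)}(\Q)$ is non-empty. By \cite[\S10.3]{CP}, the surface $X=C^{(2)}$ then embeds in the Jacobian with good reduction, and $c_1^2(X)=(4g-9)(g-1)$. Moreover, there is an ample divisor $H$ over $\Q$ with $\deg_HX=4g(g-1)$. Apply Theorem \ref{ThmB}.
\end{proof}

\end{document}
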